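# Rational growth for every generating set: a dichotomy for relatively hyperbolic groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Neumann and Shapiro proved that a geometrically finite group of isometries of real hyperbolic space has rational growth for some finite generating set. We prove this for every finite generating set, in every group hyperbolic relative to virtually abelian subgroups. We also prove a converse: a peripheral subgroup that is virtually nilpotent but not virtually abelian forces a transcendental growth series for some generating set. In particular, a rank one lattice has rational growth for all generating sets if and only if it is cocompact or real hyperbolic.

## 1. Introduction

The growth series of a group $G$ with finite generating set $S$ is $\sum_{g\in G}t^{|g|_S}$. The complete growth series is $\sum_g g\,t^{|g|_S}\in\mathbb ZG[[t]]$. The group is *pan-rational* if its growth series is rational for every finite $S$.

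### Previous results

The following groups are known to be pan-rational:

- word hyperbolic groups, by Cannon's argument [Ca];
- virtually abelian groups, by Benson [Be];
- the Heisenberg group $H_3(\mathbb Z)$, by Duchin and Shapiro [DuS].

In the first two cases the complete series is also rational [GN, Li]. Stoll [St] showed that $H_5(\mathbb Z)$ has both rational and transcendental growth series.

Neumann and Shapiro [NS, Theorem 4.3] proved that a geometrically finite subgroup of $\mathrm{Isom}(\mathbb H^n)$ has *some* generating set with rational growth. The strongest extension I know is due to Antolín and Ciobanu [AC]. In a group hyperbolic relative to virtually abelian subgroups, every finite generating set can be *enlarged* to one with rational complete growth series.

Both proofs use the falsification by fellow traveller property, which makes the language of geodesics regular. This method cannot reach all generating sets. Even in a virtually abelian group the geodesics need not be regular [NS, §4], and there may be no regular geodesic normal form [NS2].

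### New results

**Theorem A.** *Let $G$ be finitely generated and hyperbolic relative to virtually abelian subgroups. Let $S$ be any finite set generating $G$ as a monoid, with any positive integer weights. Let $K\le G$ be relatively quasiconvex, for example $K=G$.*

*Then there is a finite automaton with edges labelled in $G\times\mathbb N$, all of whose cycles have positive weight, such that multiplying labels gives a bijection from accepted paths to $\{(g,|g|_S):g\in K\}$. In particular, $\sum_{g\in K}g\,t^{|g|_S}$ and $\sum_{g\in K}t^{|g|_S}$ are rational.*

This applies to all geometrically finite subgroups of $\mathrm{Isom}(\mathbb H^n)$ [Bo], including hyperbolic knot groups. It also applies to limit groups, with $K$ any finitely generated subgroup [Da].

**Theorem B.** *Let $G$ be finitely generated and hyperbolic relative to proper subgroups, one of which is virtually nilpotent but not virtually abelian. Then $G$ has a finite symmetric generating set whose unweighted growth series is not D-finite, and hence is transcendental.*

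Here D-finite means satisfying a nontrivial linear differential equation with polynomial coefficients. Together the theorems give a classification.

**Corollary C.**

1. *A finitely generated group hyperbolic relative to proper virtually nilpotent subgroups is pan-rational if and only if all these subgroups are virtually abelian.*
2. *A lattice in the isometry group of a rank one symmetric space of noncompact type is pan-rational if and only if it is cocompact or the space has constant curvature.*
3. *Pan-rationality is not preserved by free products: $H_3(\mathbb Z)*\mathbb Z$ is not pan-rational.*

For (2), recall that such a lattice is hyperbolic relative to its cusp groups [Bo]. These are virtually nilpotent, and are virtually abelian exactly in constant curvature.

### Methods and credit

For Theorem A we use a normal form unrelated to $S$ and compute $S$-length along it by a min-plus recursion. The finite state idea is Cannon's [Ca]. Automata reading relative geodesics appear in [Du]. Lemma 1 adapts the treatment of periodic graphs in [NSMN, Ko].

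For Theorem B we encode finite automata in generating sets, elaborating on an example of Cannon in [NS, §4]. We construct fourteen generating sets whose growth series are values of one rational function of degree at most six. Thirteen of the arguments are rational series, and the last has a natural boundary. Interpolation then shows that the fourteen values cannot all be D-finite.

## 2. Quoted results

Let $G$ be finitely generated and hyperbolic relative to a finite family $\{P_\lambda\}$. Fix a finite symmetric generating set $X$, and put $\mathcal A=X\sqcup\bigsqcup_\lambda(P_\lambda\setminus\{1\})$. *Relative* paths are paths in the Cayley graph over $\mathcal A$. A subgroup $K$ is *relatively quasiconvex* if the vertices of relative geodesics with endpoints in $K$ stay within bounded $d_X$-distance of $K$.

Two $P_\lambda$-edges are *connected* if they lie in the same left coset of $P_\lambda$. Call a relative path *good* if it is a $(1,2)$-quasigeodesic and no two of its edges are connected. Relative geodesics are good.

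**(R1)** [Os, Propositions 2.29, 2.36] Each $P_\lambda$ is finitely generated. The group $P_\lambda\cap gP_\mu g^{-1}$ is finite unless $\lambda=\mu$ and $g\in P_\lambda$.

**(R2)** [Os, Theorem 3.23] For each $k$ there is $\varepsilon(k)$ such that any two good paths whose corresponding endpoints are $k$-close in $d_X$ satisfy the following, with distances in $d_X$.

- Each vertex of one is $\varepsilon(k)$-close to a vertex of the other.
- Each peripheral edge of one of length greater than $\varepsilon(k)$ is connected to an edge of the other.
- Connected edges have $\varepsilon(k)$-close corresponding endpoints.

**(R3)** [DS, Lemma 4.15] A $d_X$-quasigeodesic with endpoints within $k$ of $P_\lambda$ stays within bounded distance of $P_\lambda$. The bound depends only on $k$ and the quasigeodesic constants.

**(R4)** [Hr, Lemma 8.8] Each vertex of a relative geodesic is within bounded $d_X$-distance of any $d_X$-quasigeodesic with the same endpoints. The bound depends only on the quasigeodesic constants.

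**(R5)** [Si, Lemma 2.10, Theorem 2.14] Fix a word metric $d$ from a finite symmetric generating set. For a peripheral left coset $Z$, let $\pi_Z$ be a nearest point projection, and put $d_Z(\xi,\eta)=d(\pi_Z\xi,\pi_Z\eta)$. We choose the projections $G$-equivariantly, which is possible because $G$ acts freely on itself. There is $\kappa$ such that, for distinct peripheral cosets $Z,Z'$:

- **(P1)** $\operatorname{diam}\pi_Z(Z')\le\kappa$.
- **(P2)** If $d_Z(\xi,\eta)>\kappa$, every geodesic from $\xi$ to $\eta$ passes within $\kappa$ of $\pi_Z\xi$ and of $\pi_Z\eta$. In particular, always $d_Z\le d+2\kappa$.
- **(P3)** If $\xi\in G$, $\zeta\in Z$ and $\zeta'\in Z'$, then $d_Z(\xi,\zeta')\le\kappa$ or $d_{Z'}(\xi,\zeta)\le\kappa$.

Property (P3), Behrstock's inequality, follows from the other two after enlarging $\kappa$. Indeed, if $d_Z(\xi,\zeta')>2\kappa$, a geodesic from $\xi$ to $\pi_{Z'}\xi$ contains a point $\eta$ within $\kappa$ of $Z$. Since $\pi_{Z'}\xi$ is also a nearest point of $Z'$ to $\eta$, (P2) gives $d_{Z'}(\xi,\eta)\le2\kappa$. Hence $d_{Z'}(\xi,\zeta)\le6\kappa$.

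**(R6)** [AMO, Lemmas 3.1, 3.3, 3.8, 4.3, 4.4] Suppose the $P_\lambda$ are proper and $G$ is not virtually cyclic. Then $G$ has a maximal finite normal subgroup $E$, and $G/E$ is hyperbolic relative to the images of the $P_\lambda$, which are proper. If $E=1$, there is $w$ of infinite order such that $G$ is hyperbolic relative to $\{P_\lambda\}\sqcup\{\langle w\rangle\}$.

**(R7)** [GS, ES] For a subset of $\mathbb Z^r$, the following are equivalent.

- It is *definable*, meaning first order definable in $(\mathbb Z,+,<)$.
- It is the image of a regular language under a monoid homomorphism.
- It is a finite disjoint union of sets $b_0+\mathbb Nb_1+\dots+\mathbb Nb_k$ with $b_1,\dots,b_k$ linearly independent.

## 3. Proof of Theorem A

In each $P_\lambda$ choose a finite index normal subgroup $N_\lambda\cong\mathbb Z^{r_\lambda}$ and coset representatives. This identifies $P_\lambda$ with finitely many copies of $\mathbb Z^{r_\lambda}$, so we can speak of definable subsets of $\mathcal A^k\times\mathbb Z^l$. Multiplication in $P_\lambda$ is definable, as are its subgroups and their cosets. Fix a definable total order on $\mathcal A$, for instance a lexicographic order in these coordinates.

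A *definable automaton* is a finite automaton whose edges are labelled by definable subsets of $\mathcal A$ or by the empty word. Finitely many labels generate a finite Boolean algebra, whose atoms can be treated as a finite alphabet. Hence determinization and the usual closure properties of regular languages hold.

Note that $S$-geodesics are uniform $d_X$-quasigeodesics.

**Lemma 1.** *For fixed $u,v\in G$, the function $s\mapsto|usv|_S$ on $\mathcal A$ is definable.*

*Proof.* It suffices to treat $s=\nu p$, with $p\in P_\lambda$ fixed and $\nu\in N=N_\lambda$. By (R3), all $S$-geodesics from $u^{-1}$ to the points $\nu pv$ lie in a finite union of distinct cosets $Ne_1,\dots,Ne_k$.

Form a graph on $e_1,\dots,e_k$ with an edge $e_i\to e_j$ labelled $(\nu',\text{weight}(a))$ whenever $a\in S$, $\nu'\in N$ and $e_ia=\nu'e_j$. Write $u^{-1}=\nu_0e_i$ and $pv=\nu_1e_j$. Then $|u\nu pv|_S$ is the least $n$ such that $(\nu_0^{-1}\nu\nu_1,n)$ is the total label of a path from $e_i$ to $e_j$. The set of total labels is definable by (R7), and so is this minimum. ∎

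There are finitely many relative geodesics between two points, by (R2). Let $L\subset\mathcal A^*$ consist of the lexicographically least relative geodesic word for each element of $G$. It is closed under taking subwords.

**Lemma 2.** *The set $L_K$ of words in $L$ with value in $K$ is accepted by a definable automaton.*

*Proof.* Say that $w'$ *$C$-tracks* $w$ if blanks, of value $1$, can be inserted in the two words to make them equally long, in such a way that corresponding prefixes have $C$-close values in $d_X$ and their numbers of nonblank letters differ by at most $C$.

*Step 1: there is $C$ such that good paths with the same endpoints $C$-track each other.* Put $\varepsilon=\varepsilon(0)$ and $\varepsilon'=\max(\varepsilon(\varepsilon),\varepsilon,1)$. Call an edge *long* if it, or an edge of the other path connected to it, has $d_X$-length greater than $\varepsilon'+2\varepsilon$. By (R2), long edges come in connected pairs, both members of which have length greater than $\varepsilon'$. Applying (R2) to the initial segments preceding a pair shows that the pairs occur in the same order on both paths. Align the two edges of each pair.

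The complementary segments come in pairs with $\varepsilon$-close endpoints, and their edges have bounded $d_X$-length. Their numbers of edges differ by at most $2\varepsilon+2$. The $k$-th vertex of one is $\varepsilon'$-close to the $l$-th vertex of the other for some $l$, and necessarily $|k-l|\le\varepsilon+\varepsilon'+2$. Align these segments letter by letter, padding the shorter one at its end. Corresponding prefixes now have uniformly close values. Being $(1,2)$-quasigeodesics, they also have uniformly close lengths.

*Step 2: forbidden subwords.* Call $w$ *bad* in either of two cases:

- $w$ consists of two letters from the same $P_\lambda$;
- $w$ is $C$-tracked by a word of the same value which is shorter, or is equally long and has a smaller first letter.

No word of $L$ has a bad subword. Conversely, let $w$ be a minimal subword outside $L$ of some word. Its proper subwords are geodesic, so it is a $(1,2)$-quasigeodesic.

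If two of its edges are connected, they must be the first and last. Deleting the last letter then leaves a geodesic with value in $P_\lambda$. So $w$ has length two and is bad.

Otherwise $w$ is good, and is $C$-tracked by its normal form. If the two have equal length, their first letters differ by minimality. So again $w$ is bad. Thus $L$ is the set of words with no bad subword.

*Step 3: bad words are accepted by a definable automaton.* For fixed $u,v\in G$, the relation $ua'=av$ on letters or blanks $a,a'$ is definable. Indeed, for $a\in P_\lambda$ and $a'\in P_\mu$ it has finitely many solutions by (R1), unless $\lambda=\mu$ and $u,v\in P_\lambda$. In that case it is an equation in $P_\lambda$. The remaining cases are finite.

A nondeterministic automaton reading $w$ can therefore guess a tracking word, storing the bounded differences of values and of lengths. If the two first letters are aligned, comparing them is a definable condition. If not, the earlier one faces a blank, so it has $d_X$-length at most $2C$ and can be stored until the other arrives. Hence the bad words, and therefore $L$, are accepted by definable automata.

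*Step 4: the subgroup.* Prefixes of words in $L_K$ have values in finitely many cosets $Ku$. Take these cosets as states, with $K$ as start and accept state. The transition set $\{s\in P_\lambda:Kus=Ku'\}$ is empty or a coset of a subgroup of $P_\lambda$, so it is definable. Intersecting this automaton's language with $L$ gives $L_K$. ∎

**Lemma 3.** *There is a finite set $E\subset G$ containing $1$ such that every nonempty relative geodesic word satisfies*
$$|s_1\cdots s_n|_S=\min\Big\{\sum_{k=1}^n|b_{k-1}^{-1}s_kb_k|_S\ :\ b_k\in E,\ b_0=b_n=1\Big\}.$$

*Proof.* The inequality $\le$ holds for any $E$. Put $g_k=s_1\cdots s_k$, and let $\gamma(0),\dots,\gamma(M)$ be the vertices of an $S$-geodesic from $1$ to $g_n$. By (R4), choose $t_k$ with $\gamma(t_k)$ uniformly close to $g_k$, taking $t_0=0$ and $t_n=M$.

Let $j<k$. The path $\gamma[0,t_k]$, followed by a short path to $g_k$, is a uniform quasigeodesic. By (R4), $g_j$ is uniformly close to $\gamma(t)$ for some $t\le t_k$. So $t_j-t_k\le t_j-t$ is uniformly bounded above.

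Thus $t'_k=\max_{j\le k}t_j$ is nondecreasing, and $b_k=g_k^{-1}\gamma(t_k')$ lies in a fixed finite set. These $b_k$ give equality. ∎

For $w\in\mathcal A^*$ define $m_w:E\to\mathbb N$ recursively by
$$m_\emptyset(b)=|b|_S,\qquad m_{ws}(b')=\min_{b\in E}\big(m_w(b)+|b^{-1}sb'|_S\big).$$
By Lemma 3 and the triangle inequality, $m_w(1)$ is the $S$-length of the value of $w$ whenever $w\in L$. The triangle inequality also gives
$$|m_w(b)-m_w(1)|\le\max(|b|_S,|b^{-1}|_S).$$
So there are only finitely many *profiles* $m_w-m_w(1)$. The profile of $ws$ and the increment $m_{ws}(1)-m_w(1)$ depend only on $s$ and the profile of $w$. By Lemma 1, both are definable functions of $s$.

Take a deterministic automaton for $L_K$ and add the profile to its state. Each edge now carries a definable set of pairs $(s,\text{increment})$. By (R7), this set is a finite disjoint union of sets
$$\big\{(\nu_1^{n_1}\cdots\nu_k^{n_k}p,\ n_1a_1+\dots+n_ka_k+a_0):n_i\in\mathbb N\big\},$$
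in which the parameters $n_i$ are unique. Replace the edge by one path for each of these sets. The path has $k$ new interior vertices, the $i$-th of which carries a loop labelled $(\nu_i,a_i)$. Its last edge is labelled $(p,a_0)$, and its other edges $(1,0)$.

We obtain a finite automaton over $G\times\mathbb Z$ whose accepted paths biject with $\{(g,|g|_S):g\in K\}$. Delete the states that lie on no accepted path. Every cycle has positive weight, since otherwise pumping it would give infinitely many elements of bounded length.

To remove negative weights, let $\mu(q)$ be the least weight of a path from the start to $q$. Add $\mu(q)-\mu(q')$ to the weight of each edge $q\to q'$. Then join each accept state $q$ to a new, unique accept state by an edge labelled $(1,\mu(q))$. All weights are now nonnegative, and the weights of accepted paths and of cycles are unchanged.

The complete series is an entry of $(\mathrm{Id}-M(t))^{-1}$, where $M(t)$ is the transition matrix over $\mathbb NG[t]$ and $M(0)$ is nilpotent. This proves Theorem A. ∎

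## 4. Theorem B: automata in a nilpotent cusp

From now on $G$ is as in Theorem B, and $P$ is a peripheral subgroup that is virtually nilpotent but not virtually abelian.

We may assume that the maximal finite normal subgroup $E$ is trivial. Indeed, $G/E$ satisfies the same hypotheses by (R6), since a torsion-free finite index subgroup of $P$ embeds in it. If $\bar S$ generates $G/E$ with growth series $F$, then the preimage of $\bar S\cup\{1\}$ generates $G$ with growth series $|E|F+(|E|-1)(t-1)$.

Call a word in $T^{\pm1}$ *mixed* if it contains both a letter of $T$ and a letter of $T^{-1}$.

**Lemma 4.** *There are $A,B,z\in P$ and a finite symmetric generating set $S_0$ of $G$ with the following properties, where $T=\{B\}\cup\{Az^k:|k|\le210\}$.*

1. *The element $z$ has infinite order and commutes with $A$ and $B$, and $BA=ABz^{14}$.*
2. *$T\subset S_0$, and every positive word in $T$ is $S_0$-geodesic.*
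3. *Mixed words of length two or three have values of $S_0$-length at most one.*

*Proof.* Let $N\lhd P$ be torsion-free nilpotent of finite index. It is not abelian. Write $\bar g$ for the image of $g\in N$ in $N^{ab}\otimes\mathbb Q$, and give this space a rational inner product invariant under $P/N$.

Choose a noncentral $c_0$ in the second centre of $N$, and $a\in N$ not commuting with it. The map $g\mapsto[c_0,g]$ is a homomorphism to the torsion-free centre, so $\bar a\ne0$. Choose $c=c_0^ka^l$ with $k>0$ and $\bar c\perp\bar a$. Then $[c,a]=c^{-1}a^{-1}ca$ is central and has infinite order. For a large multiple $n$ of $14$, put
$$A=a^n,\qquad B=a^nc,\qquad z=[c,a]^{n/14}.$$
Let $S_0$ consist of $X$, $T^{\pm1}$, and the nontrivial values of the mixed words of length two or three. Then (1) and (3) hold.

Choose coset representatives $r$ for $N$ in $P$, including $1$, and set $\varphi(\nu r)=\langle\bar\nu,\bar a\rangle$ for $\nu\in N$. Put $\Phi=\varphi\circ\pi_P$, using the projection for $d_X$. We estimate $|\Phi(gs)-\Phi(g)|$ for $s\in S_0$.

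If $s\in X$ or $g\notin P$, then (P1) and (P2) bound this difference independently of $n$. Otherwise $g=\nu r$ and $s\in N$, with $\bar s=\epsilon n\bar a+j\bar c$ for some integers $|\epsilon|\le1$ and $|j|\le2$. The difference is then $|\langle\bar s,r^{-1}\cdot\bar a\rangle|$.

If $r^{-1}\cdot\bar a=\pm\bar a$, this is at most $n\|\bar a\|^2$ by orthogonality. If not, the same bound holds for large $n$, because the Cauchy–Schwarz inequality is strict. Thus $\Phi$ is $n\|\bar a\|^2$-Lipschitz for $S_0$ when $n$ is large. It takes the value $kn\|\bar a\|^2$ on every positive word of length $k$, which proves (2). ∎

From now on $|\cdot|$ and $d$ refer to $S_0$. Put $\omega=z^{14}$. By (1), $\langle A,B\rangle$ is a Heisenberg group with centre $\langle\omega\rangle$. The elements $1,z,\dots,z^{13}$ lie in distinct cosets of it.

For $m=(m_1,\dots,m_{14})\in\{0,\dots,13\}^{14}$ we define a labelled directed graph $\Delta_m$. Its vertex set $I$ consists of a source $\iota$, a sink $o$, and three vertices $q_1,q_2,q_3$ for each $q=1,\dots,14$. For $q\le13$, the $q$-th branch is
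$$\iota\xrightarrow{\ Az^{14q+m_q}\ }q_1\xrightarrow{\ B\ }q_2\xrightarrow{\ A\ }q_3\xrightarrow{\ Az^{-14q}\ }o,$$
with loops labelled $A,B,A$ at $q_1,q_2,q_3$ respectively. Branch $14$ is the same, except that $A$ and $B$ are interchanged on the three loops and the two middle edges.

A *walk* may traverse edges backwards, reading inverse labels. Let $\lambda_{ij}(p)$ be the least length of a walk from $i$ to $j$ with value $p$, or $\infty$ if there is none. Since $\lambda_{ij}(p)\ge|p|$, we can define the *saving*
$$\sigma^m_{ij}(p)=\max\big(0,\ |p|+2-\lambda_{ij}(p)\big)\in\{0,1,2\},\qquad p\in P\setminus\{1\}.$$
Let $f_{ij}^s=\sum t^{|p|}$, summed over the $p\in P\setminus\{1\}$ with saving $s$.

**Lemma 5.** *If $\{i,j\}\ne\{\iota,o\}$, then $f^s_{ij}$ is independent of $m$. Moreover $f^1_{\iota o}=f^1_{o\iota}=0$ and $f^2_{\iota o}=f^2_{o\iota}=:f$. Put*
$$J=\frac{t^2}{(1-t)^3},\qquad \Theta=\sum_{r,s\ge1}(\gcd(r,s)-1)\,t^{r+s}.$$
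*For suitable choices of $m$, the series $f$ takes each of the values*
$$f_0=t^2(2J-\Theta),\qquad f_r=(r+1)t^2J\quad(1\le r\le13).$$

*Proof.* By Lemma 4, a nonempty walk that is entirely forwards or entirely backwards gives saving $2$. A mixed walk of length two with nontrivial value gives saving $1$. A longer mixed walk contains a mixed subwalk of length three, so its length is at least $|p|+2$ and it gives no saving.

Only the edges at $\iota$ depend on $m$. Changing $m_q$ multiplies the values of all forward walks from $\iota$ to $q_1,q_2,q_3$ by one power of $z$, and preserves their lengths.

The mixed walks of length two that use an edge at $\iota$, other than immediate reversals, join $\iota$ with $q_1$, or join $q_1$ with $q'_1$ for $q\ne q'$. There is exactly one for each such ordered pair. Its value is nontrivial for every $m$. It has $\varphi=0$, so it is not the value of a forward or backward walk. This proves the independence.

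No walk of length two joins $\iota$ and $o$. Reversing walks shows that $f^s_{\iota o}=f^s_{o\iota}$.

Put $\mathcal U=\{A^iB^jA^k:i\ge0,\ j,k\ge1\}$, and define $\mathcal U'$ by interchanging $A$ and $B$. The forward walks from $\iota$ to $o$ have values
$$\bigcup_{q\le13}z^{m_q}A\,\mathcal UA\ \cup\ z^{m_{14}}A\,\mathcal U'A.$$
We have
$$A^iB^jA^k=A^{i+k}B^j\omega^{jk},\qquad B^{i'}A^{j'}B^{k'}=A^{j'}B^{i'+k'}\omega^{i'j'}.$$
Both parametrizations are therefore injective, and both sets have generating function $J$.

The elements of $\mathcal U\cap\mathcal U'$ with $A$-exponent $r$ and $B$-exponent $s$ correspond to solutions of $sk=i'r$ with $1\le k\le r$ and $0\le i'<s$. There are $\gcd(r,s)-1$ of these. So $m=0$ gives $f_0$.

Finally, take $m_q=\min(q,r)-1$ for $q\le13$, and $m_{14}=13$. This gives $r+1$ disjoint sets, and hence $f_r$. ∎

## 5. Encoding the automata in a free product

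Let $\widehat G=G*F(Y)$, where $Y=\{u_i,v_i:i\in I\}$. Put $x_i=u_iv_i$, so that $\{u_i,x_i\}$ is also a basis of $F(Y)$. Let $\ell_0$ be word length in $\widehat G$ for $S_0\cup\{u_i,x_i\}^{\pm1}$. Obtain $\widehat S_m$ from this set by adding $(x_i^{-1}\tau x_j)^{\pm1}$ for each edge $i\xrightarrow{\tau}j$ of $\Delta_m$.

We write elements of $\widehat G$ as reduced words
$$W=g_0s_1g_1\cdots s_ng_n,\qquad s_k\in Y^{\pm1},\quad g_k\in G,$$
where $g_k\ne1$ if $s_{k+1}=s_k^{-1}$. A *site* of $W$ is a subword
$$x_i^{-1}px_j=v_i^{-1}u_i^{-1}\,p\,u_jv_j,\qquad p\in P\setminus\{1\}.$$
Distinct sites are disjoint. On substituting $v_i=u_i^{-1}x_i$, the only cancellations occur in subwords $(u_iv_i)^{\pm1}$. Hence the sites are the same in the two bases, and
$$\ell_0(W)=\sum|g_k|+\#\{u_i^{\pm1}\}+2\,\#\{v_i^{\pm1}\}-2\,\#\{(u_iv_i)^{\pm1}\},\tag{1}$$
where $\#$ counts occurrences in $W$.

For any family $\sigma$ of functions $\sigma_{ij}:P\setminus\{1\}\to\{0,1,2\}$, put
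$$\ell_\sigma(W)=\ell_0(W)-\sum_{\text{sites }x_i^{-1}px_j}\sigma_{ij}(p).\tag{2}$$
Each site contributes at least three to $\ell_0$, so $\ell_\sigma\ge\ell_0/3$.

**Lemma 6.** *Word length for $\widehat S_m$ is $\ell_{\sigma^m}$.*

*Proof.* Let $\mathcal B$ be the subgraph of the Cayley graph with vertices $G\cup\bigcup_iGx_i$ and the following edges:

- $(g,gs)$ for $s\in S_0$;
- $(g,gx_i)$ for $i\in I$;
- $(gx_i,g\tau x_j)$ for each edge $i\xrightarrow{\tau}j$ of $\Delta_m$.

The Cayley graph is the union of the translates of $\mathcal B$ and the $u_i$-edges. By the normal form theorem for free products, the incidence graph between these pieces and their vertices is a tree. So word length is the sum of the distances across the pieces met by the normal form in the basis $\{u_i,x_i\}$.

The retraction $gx_i\mapsto g$ collapses the $x_i$-edges of $\mathcal B$ and sends its other edges to $S_0$-edges. Hence the distances in $\mathcal B$ from $1$ to $g$ and to $gx_j$ are $|g|$ and $|g|+1$.

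A path in $\mathcal B$ from $x_i$ to $gx_j$ either meets $G$ or is a walk in $\Delta_m$ with value $g$. So that distance is $\min(|g|+2,\lambda_{ij}(g))$. For distinct endpoints it is less than $|g|+2$ only if $g\in P\setminus\{1\}$, and the difference is then $\sigma^m_{ij}(g)$. ∎

## 6. Mapping the free product to $G$

By (R6), we can add infinite cyclic subgroups $\langle w_{y,l}\rangle$ to the peripheral family, one for each $y\in Y$ and $1\le l\le14$. Use (R5) for this enlarged family and the metric $d$.

Let $D$ be large. Throughout, $O(1)$ denotes a quantity bounded independently of $D$ and $m$. Choose powers $w_{y,l}^{n_{y,l}}$ of length $D+O(1)$. Define a retraction $\widehat G\to G$ by
$$y\mapsto w_{y,1}^{n_{y,1}}\cdots w_{y,14}^{n_{y,14}}.$$
Let $S_m$ be the image of $\widehat S_m$. These are our generating sets. A preimage of $g\in G$ is called a *lift*. The $S_m$-length of $g$ is the least value of $\ell_{\sigma^m}$ on its lifts.

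A *bridge* is a pair $(h,y)\in G\times Y$. Its *corners* are $b_0=h$ and $b_l=b_{l-1}w_{y,l}^{n_{y,l}}$, and its *ends* are $b_0$ and $b_{14}$. Its fourteen *cosets* are $Z_l=b_{l-1}\langle w_{y,l}\rangle$. Thus $Z_l$ contains $b_{l-1}$ and $b_l$.

**Lemma 7.** *The following hold for large $D$.*

1. *$\pi_{Z_l}(Z_j)$ lies within $\kappa$ of $b_{l-1}$ if $j<l$, and within $\kappa$ of $b_l$ if $j>l$.*
2. *If $j<l$, $\zeta\in Z_j$ and $\zeta'\in Z_l$, then*
$$d(\zeta,\zeta')=d(\zeta,b_j)+(l-1-j)D+d(b_{l-1},\zeta')+O(1).$$
*In particular, $d(b_j,b_l)=|l-j|D+O(1)$.*
3. *The union of the cosets of a bridge projects to a set of diameter at most $14\kappa$ in every other peripheral coset.*
4. *Distinct bridges share at most one coset.*

*Proof.* For $l=j+1$, statement (1) is (P1). If it holds for some $l>j$, then $d_{Z_l}(\zeta,b_l)>\kappa$ for $\zeta\in Z_j$. Since $b_l\in Z_l\cap Z_{l+1}$, (P3) gives $d_{Z_{l+1}}(\zeta,b_l)\le\kappa$. This proves (1) for $j<l$, and the other case is symmetric.

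By (1) and (P2), a geodesic from $\zeta$ to $\zeta'$ passes within $2\kappa$ of $b_{l-1}$. Induction on $l-j$ gives (2). Statement (3) follows from (P1), because consecutive cosets meet.

Bridges that share a coset have the same letter $y$, and the coset has the same index in both. Suppose they share $Z_j$ and $Z_l$ with $j<l$. By (1) and (3) they share every coset in between. So they share $Z_j\cap Z_{j+1}$, which is $\{b_j\}$ by (R1). Hence they are equal. ∎

A lift $W=g_0s_1\cdots s_ng_n$ of $g$ traces a path in $G$ that crosses bridges $e_1,\dots,e_n$. Write $e_k^-$ and $e_k^+$ for the ends at which it enters and leaves $e_k$. Put $e_0^+=1$ and $e_{n+1}^-=g$. Call all these points *stations*.

The pair $(e_k^+,e_{k+1}^-)$ is a *gap*, with label $g_k$. A gap $(\xi,\eta)$ *hits* a coset $Z$ if $d_Z(\xi,\eta)>\kappa$. By (P1):

> A gap with label in $P$ hits no coset of any bridge. $\qquad(*)$

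Call $W$ *tight* if it satisfies both of the following conditions, which do not involve $m$.

- **(T1)** Each bridge of $W$ has at least five cosets hit by neither adjacent gap.
- **(T2)** No gap of $W$ hits ten or more cosets of a single bridge in $G\times Y$.

**Lemma 8.** *For large $D$ and every $m$, a lift of $g$ that minimizes $\ell_{\sigma^m}$ is tight.*

*Proof.* By (1) and (2), cutting a word between two of the symbols $g_k,s_k$ increases the total length by at most four. So a subword of a minimizing lift is at most eight longer than any element with the same image in $G$.

*(T1).* After inverting $W$ if necessary, let the gaps adjacent to a bridge be $(\xi,b_0)$ and $(b_{14},\eta)$. Let $l$ be the largest index of a coset hit by the first gap, or $1$ if there is none. Let $l'$ be the smallest index hit by the second gap, or $14$ if there is none.

By (P2) and Lemma 7, geodesics across these gaps pass within $O(1)$ of $b_{l-1}$ and $b_{l'}$ respectively. Put $r=l'-l+1$. Going from $\xi$ to $\eta$ by way of $b_{l-1}$ and $b_{l'}$ gives
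$$d(\xi,\eta)\le d(\xi,b_0)+d(b_{14},\eta)+(|r|+r-14)D+O(1).$$
If $r\le6$, replacing the bridge and its two gaps by a single element of $G$ saves at least $2D-O(1)$, which is impossible. So $r\ge7$, and at least five indices lie strictly between $l$ and $l'$.

*(T2).* Suppose a gap $(\xi,\eta)$ hits cosets $Z_l$ and $Z_{l'}$ of one bridge, with $l'-l\ge9$. A geodesic across the gap passes within $\kappa$ of both. After interchanging $\xi$ and $\eta$ if necessary, Lemma 7(2) gives
$$d(\xi,\eta)\ge d(\xi,b_l)+8D+d(b_{l'-1},\eta)-O(1).$$
The route from $\xi$ to $b_0$, across the bridge, and on to $\eta$ costs at most
$$d(\xi,b_l)+6D+d(b_{l'-1},\eta)+O(1).$$
This again saves $2D-O(1)$, which is impossible. ∎

Consecutive bridges of a tight word are distinct. Indeed, an immediate reversal is not reduced, and a repeat in the same direction has an intervening gap that hits all fourteen cosets.

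Call a coset of $e_k$ *free* if neither adjacent gap hits it and it belongs to neither neighbouring bridge. By (T1) and Lemma 7(4), every bridge of a tight word has at least three free cosets.

**Lemma 9.** *Let $D$ be large, let $W$ be a tight lift of $g$, and let $Z$ be a free coset of $e_k$. All stations up to $e_k^-$ project within $16\kappa$ of $\pi_Z(e_k^-)$. All stations from $e_k^+$ onwards project within $16\kappa$ of $\pi_Z(e_k^+)$. Consequently $d_Z(1,g)=D+O(1)$, and no bridge occurs twice in $W$.*

*Proof.* We prove the first assertion by induction on $k$. It is clear for $e_k^-$ and $e_{k-1}^+$. Let $\xi$ be an earlier station. Choose a free coset $Z'$ of $e_{k-1}$, and points $\zeta\in Z$ and $\zeta'\in Z'$. Freeness and Lemma 7(3) give
$$d_{Z'}(e_{k-1}^+,\zeta)\le15\kappa,\qquad d_Z(\zeta',e_k^-)\le15\kappa.$$
By induction and Lemma 7(1), $d_{Z'}(\xi,\zeta)\ge D-O(1)>\kappa$. So (P3) gives $d_Z(\xi,\zeta')\le\kappa$, which proves the first assertion. The second is symmetric. The consequences follow from $d_Z(e_k^-,e_k^+)=D+O(1)$. ∎

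Call a bridge of $W$ *protected* if both adjacent gaps have labels in $P$. The trivial label is allowed.

**Lemma 10.** *Let $D$ be large, let $W,W'$ be tight lifts of $g$, and let $e$ be a protected bridge of $W$. Then $W'$ crosses $e$ in the same direction as $W$. Any other common bridge lies on the same side of $e$ in both words. Consecutive protected bridges of $W$ are consecutive in $W'$.*

*Proof.* By $(*)$, the bridge $e$ has at least twelve free cosets in $W$. Each satisfies $d_Z(1,g)=D+O(1)$.

Suppose $e$ is not among the bridges $e'_1,\dots,e'_n$ of $W'$. For each $k$ choose a free coset $Z'_k$ of $e'_k$ that is not a coset of $e$, and a point $\zeta_k\in Z'_k$. The cosets of $e$ together have projection of diameter $O(1)$ on $Z'_k$. This projection is therefore far from $\pi_{Z'_k}(1)$ or far from $\pi_{Z'_k}(g)$. By (P3), one of the following holds:

- (i) $d_Z(1,\zeta_k)\le\kappa$ for all cosets $Z$ of $e$;
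- (ii) $d_Z(\zeta_k,g)\le\kappa$ for all cosets $Z$ of $e$.

Let $k$ be the largest index satisfying (i), or $0$ if there is none. Then $k=n$, or $k+1$ satisfies (ii).

At least ten of the twelve free cosets $Z$ belong to neither $e'_k$ nor $e'_{k+1}$, ignoring whichever of these does not exist. For such $Z$, Lemma 7(3) shows that the endpoints of the $k$-th gap of $W'$ project within $O(1)$ of $\pi_Z(1)$ and $\pi_Z(g)$. So this gap hits ten cosets of $e$, contradicting (T2). Thus $W'$ crosses $e$.

The bridge $e$ has at least twelve free cosets in $W$ and at least three in $W'$, so some coset is free in both. By Lemma 9, projection to this coset detects the direction of crossing, and also the side on which any other bridge lies.

Finally, let $e,e''$ be consecutive protected bridges of $W$. If a bridge of $W'$ lay between them, the gap of $W$ from $e$ to $e''$ would hit its free cosets, by Lemma 9. This contradicts $(*)$. ∎

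Fix $D$ large enough for Lemmas 7–10.

## 7. Counting

Let $\circ$ be an extra symbol. For $h\in G$ and $j,i\in I\cup\{\circ\}$, let $\mathcal T(j,h,i)$ be the set of tight lifts of $h$ that begin with $u_j$ and end with $u_i^{-1}$. Here and below, a condition with index $\circ$ is omitted. Call $(j,h,i)$ an *atom* if:

- $\mathcal T(j,h,i)$ is nonempty, and none of its members has a site;
- some member begins with $x_j$;
- some member ends with $x_i^{-1}$.

A *chain* is a sequence $\mathfrak a_0,p_1,\mathfrak a_1,\dots,p_n,\mathfrak a_n$ with $n\ge0$, where $p_k\in P\setminus\{1\}$ and each $\mathfrak a_k=(j_k,h_k,i_k)$ is an atom. We require $j_k=\circ$ exactly when $k=0$, and $i_k=\circ$ exactly when $k=n$.

**Lemma 11.** *The map sending a chain to $g=h_0p_1h_1\cdots p_nh_n$ is a bijection onto $G$. The tight lifts of $g$ are exactly the words*
$$W_0p_1W_1\cdots p_nW_n,\qquad W_k\in\mathcal T(\mathfrak a_k).\tag{3}$$

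*Proof.* If words $W_k$ have the prescribed first and last letters, their product as in (3) is reduced as written. By $(*)$, it is tight if and only if every $W_k$ is tight. Each of its sites either lies inside some $W_k$ or has some $p_k$ as its middle term.

A *core* of $g$ is the pair of bridges corresponding to $u_i^{-1}$ and $u_j$ in a site of some tight lift of $g$. These two bridges are protected in that lift. By Lemma 10, every tight lift of $g$ crosses them consecutively and in the same directions. The cores occur in the same order in all tight lifts. Distinct cores are disjoint, since either bridge of a core, with its direction, determines the other.

Given a chain, each $p_k$ is the middle term of a site in some product (3), and so determines a core of $g$. Hence every tight lift of $g$ has the form (3), and $g$ has no other cores. The chain is therefore recovered by cutting any tight lift at all cores. This proves injectivity.

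Conversely, every $g$ has a tight lift by Lemma 8. Cut it at the middle gaps of all the cores of $g$. This produces triples $\mathfrak a_k$ and elements $p_k$ for which the tight lifts are again exactly the products (3). A site in a member of $\mathcal T(\mathfrak a_k)$ would give a further core, so there is none. Each core comes from a site in some tight lift, which gives the other two conditions for an atom. ∎

For any family $\sigma$ as in §5, let $\|g\|_\sigma$ be the minimum of $\ell_\sigma$ over the tight lifts of $g$. Put $F_\sigma=\sum_gt^{\|g\|_\sigma}$. This is a power series because $\ell_\sigma\ge\ell_0/3$. By Lemmas 6 and 8, $F_{\sigma^m}$ is the growth series of $(G,S_m)$.

**Lemma 12.** *There are polynomials $R_1,R_2$ of degree at most six over $\mathbb Q((t))$ with the following properties. The rational function $R=R_1/R_2$ is nonconstant. For every $m$, the series $f$ of Lemma 5 satisfies $R_2(f)\ne0$ and $F_{\sigma^m}=R(f)$.*

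*Proof.* Fix $\sigma$, and minimize over the products (3) from left to right. After an atom with right index $i\neq\circ$, let $\mu$ be the least cost so far. Let $\mu'$ be the least cost among products ending in $x_i^{-1}$. Record the state $(i,\delta)$, where
$$\delta=\min(2,\mu'-\mu)\in\{0,1,2\}.$$

Suppose the chain continues with $p$ and an atom $\mathfrak a$ of left index $j$. Put $\rho=\max(0,\sigma_{ij}(p)-\delta)$. The least cost of a product ending in a given $W\in\mathcal T(\mathfrak a)$ is
$$\mu+|p|+\ell_0(W)-\rho\cdot\mathbf 1[W\text{ begins with }x_j].$$
So the next state, and the increase of $\mu$ beyond $|p|$, depend only on $\mathfrak a$ and $\rho$.

Summing $t^{\text{increase}}$ over atoms defines four objects, all independent of $\sigma$:

- a scalar $C$, from atoms with both indices $\circ$;
- a row vector $\alpha$, indexed by the states $(i,\delta)$, from initial atoms;
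- a matrix $\Lambda$, from states $(j,\rho)$ to states $(i,\delta)$, from middle atoms;
- a column vector $\beta$, indexed by the states $(j,\rho)$, from final atoms.

Their entries are Laurent series, since only finitely many words have bounded $\ell_0$. The entries of $\Lambda$ are power series, since a word beginning with $u_j$ and ending with $u_i^{-1}$ has $\ell_0\ge2$.

Define the series $f^s_{ij}$ from $\sigma$ as in §4. Summing over $p$ gives a matrix $Q$ with entries
$$Q_{(i,\delta),(j,\rho)}=\sum_{s\,:\,\max(0,s-\delta)=\rho}f_{ij}^s\ \in\ t\,\mathbb Z[[t]].$$
By Lemma 11,
$$F_\sigma=C+\alpha(\mathrm{Id}-Q\Lambda)^{-1}Q\beta=\frac{\det\begin{pmatrix}\mathrm{Id}-Q\Lambda&-Q\beta\\ \alpha&C\end{pmatrix}}{\det(\mathrm{Id}-Q\Lambda)}.$$
The denominator has constant term $1$.

By Lemma 5, the matrix $Q$ for $\sigma^m$ depends on $m$ only through $f$. The dependence is affine, and is confined to the six rows with $i\in\{\iota,o\}$. Treating $f$ as an indeterminate, the two determinants give polynomials $R_1,R_2$ of degree at most six.

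It remains to show that $R$ is nonconstant. Take $\sigma=\sigma^m$, and obtain $\sigma'$ by setting $\sigma_{\iota o}$ and $\sigma_{o\iota}$ to zero. Then $F_{\sigma'}=R(0)$ and $\|\cdot\|_{\sigma'}\ge\|\cdot\|_\sigma$.

Choose $p$ with $\sigma_{\iota o}(p)=2$. The word $x_\iota^{-1}px_o$ is tight by $(*)$, so its image $g$ has $\|g\|_\sigma\le|p|$. By Lemma 10, every tight lift of $g$ is $W_0pW_1$, with $W_0$ ending in $u_\iota^{-1}$ and $W_1$ beginning with $u_o$. Its $\sigma'$-cost is
$$\ell_{\sigma'}(W_0)+|p|+\ell_{\sigma'}(W_1)>|p|.$$
So the ball of radius $|p|$ is strictly smaller for $\sigma'$ than for $\sigma$. Hence $R(0)\ne R(f)$. ∎

### End of the proof of Theorem B

Let $\mathbb K\subset\mathbb C((t))$ be the field of convergent Laurent series that extend meromorphically to the complement of finitely many radial half-lines $\{s\zeta:s\ge1\}$ with $\zeta\ne0$. It contains the rational functions. It also contains every convergent D-finite series, because a linear differential equation with polynomial coefficients has finitely many singular points.

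*The series $\Theta$ is transcendental over $\mathbb K$.* For $n\ge2$, its coefficient of $t^n$ is $\sum_{r=1}^{n-1}(\gcd(r,n)-1)$. This vanishes exactly when $n$ is prime. By the Skolem–Mahler–Lech theorem, the set of vanishing coefficients of a rational series is eventually periodic. So $\Theta$ is not rational.

Since $\Theta$ has integer coefficients and radius of convergence one, the Pólya–Carlson theorem shows that the unit circle is its natural boundary. Suppose $\Theta$ had a monic minimal polynomial over $\mathbb K$. Choose a point of the circle, off the half-lines, where the coefficients are holomorphic and the discriminant is nonzero. All roots are holomorphic near that point, so $\Theta$ would continue across it. This is a contradiction. Hence $\Theta$, and therefore $f_0=t^2(2J-\Theta)$, is transcendental over $\mathbb K$.

By Lemmas 5 and 12, each of $R(f_0),\dots,R(f_{13})$ is the growth series of $G$ for a finite symmetric generating set. Suppose all fourteen lie in $\mathbb K$.

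The series $f_1,\dots,f_{13}$ are distinct elements of $\mathbb K$. Consider the equations
$$U(f_r)=R(f_r)\,V(f_r)\qquad(1\le r\le13)$$
for polynomials $U,V$ of degree at most six over $\mathbb K$. These are thirteen homogeneous linear equations in fourteen coefficients, so there is a nonzero solution.

The polynomial $UR_2-VR_1$ has degree at most twelve and thirteen distinct roots, so it is zero. Thus $V\ne0$ and $R=U/V$. Since $R$ is nonconstant, $U-R(f_0)V$ is a nonzero polynomial over $\mathbb K$. It vanishes at $f_0$, contradicting the transcendence of $f_0$.

So one of the fourteen growth series lies outside $\mathbb K$. Growth series converge near $0$, so this one is not D-finite. ∎
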